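# A Near-Linear Half-Integral Erdős–Pósa Theorem for Directed Cycles via Haxell's Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every digraph contains either

1. $k$ directed cycles such that each vertex lies on at most two of them, or
2. a set of $O(k\log^{O(1)}k)$ vertices that meets every directed cycle.

This is optimal up to the power of the logarithm. The best published bound was $O(k^6)$, and it was $O(k^4)$ when each vertex may lie on four cycles.

The cycles are selected from lists of short candidates by Haxell's theorem, a final step adapted from one that Bucić, He, Huang and Saranurak use for disjoint paths in expanders. As our main tool, we show that paths of low congestion can be relinked so that almost all of them survive and each meets few others.

## 1 Introduction

A *feedback vertex set* of a digraph is a vertex set that meets every directed cycle. A family of paths or closed walks has *congestion* $c$ if no vertex lies on more than $c$ of its members. Families of congestion 2 are called *half-integral*. The Erdős–Pósa problem asks how large a minimum feedback vertex set can be when there are no $k$ cycles of a given congestion. In undirected graphs the answer is $\Theta(k\log k)$ [EP65].

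**Packing Directed Cycles.** For digraphs, Reed, Robertson, Seymour and Thomas [RRST96] proved that a bound exists, but theirs is not elementary. Seymour [Sey95] gave the bound $O(k\log k\log\log k)$ for *fractional* packings. He also gave a lower bound of $\Omega(k\log k)$, which applies to every constant congestion. Masařík, Muzi, Pilipczuk, Rzążewski and Sorge [MMPRS22] obtained polynomial bounds for congestion 2, 3 and 4. This leaves a polynomial gap between half-integral and fractional packings.

**Our Results.** We close this gap up to logarithmic factors.

**Theorem 1.1.** *There is a constant $b$ such that, for every $k\ge2$, every digraph has either $k$ distinct directed cycles with congestion 2 or a feedback vertex set of size $O(k\log^b k)$.*

| Reference | Packing | Size of feedback vertex set |
|---|---|---|
| [Sey95] | fractional | $O(k\log k\log\log k)$ |
| [MMPRS22] | congestion 4 | $O(k^4)$ |
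| [MMPRS22] | congestion 3 | $O(k^5)$ |
| [MMPRS22] | congestion 2 | $O(k^6)$ |
| **Theorem 1.1** | **congestion 2** | $O(k\log^{O(1)}k)$ |

Theorem 1.1 follows from a routing theorem, by a recursion given in Appendix A.1. A vertex set $X$ is *well-linked* if for all $A,A'\subseteq X$ of equal size there are $|A|$ vertex-disjoint paths from $A$ to $A'$.

**Theorem 1.2.** *There is a constant $a$ with the following property. Let $D$ have a feedback vertex set of size $\tau$ and a well-linked set of size at least $\tau/\ell$, where $\ell\ge\max\{2,\log\tau\}$ is an integer. Then $D$ has a set $I$ of at least $\lfloor\tau/\ell^a\rfloor$ vertices such that, for every partition of $I$ into pairs and singletons, there is a half-integral family containing, for each class, a closed walk of positive length through that class.*

Both theorems are existence statements, and we have not optimized the exponents. We do not obtain a near-linear bound for disjoint cycles.

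**Reduction to Independent Transversals.** Bucić, He, Huang and Saranurak [BHHS25] route all demands in an expander by listing the short paths for each demand and choosing one from each list under Haxell's condition [Hax95]. Our final step adapts this selection, using the graph form of Haxell's theorem.

**Theorem 1.3** ([Hax01]). *If the vertices of a graph of maximum degree at most $\Delta$ are partitioned into nonempty blocks of size at least $2\Delta$, then some independent set meets every block.*

This step needs routes that conflict with few other routes. In an expander this holds because the routes are short. In an arbitrary digraph the routes can be long, and each may cross most of the others.

**Our Technical Contribution.** Our contribution has two parts. The first is that these crossings can be removed if we do not care which source is joined to which sink.

**Lemma 1.4** (Disentangling). *Let $0<\zeta<1$, and consider $p$ paths of congestion $c$ in a digraph. Their union contains at least $(1-\zeta)p$ paths such that:*

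- *their start vertices form a sub-multiset of the original start vertices, and likewise for the end vertices;*
- *each of them meets at most $(2c/\zeta)^{O(1)}$ of the others.*

The second part builds an expander-like network in which each vertex of $D$ is used by at most two such disentangled families. This is the source of the congestion 2.

### 1.1 Related Works

**Disjoint Cycles.** A polynomial bound for the Directed Grid Theorem (see [CILNS26]) gives, through [AKKW16], a polynomial bound for disjoint cycles. That route loses polynomial factors, since bounded-degree expanders contain no grid of near-linear order. Galby, Sharma and van der Steenhoven [GSS26] prove a quartic bound for arc-disjoint cycles in Eulerian digraphs. Campos, Lopes, Nogueira and Sau [CLNS26] find brambles of congestion 2 under a polynomial bound on directed treewidth.

**Routing with Congestion.** Polylogarithmic losses with constant congestion were obtained for undirected graphs by Chuzhoy [Chu16], and for symmetric demands in planar and minor-free digraphs in [CEP18, CSS19]. Independent transversals of path families appear in [RW12, MMPRS22].

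**Borrowed Tools.** We use the following ideas from earlier work:

- passing to an Eulerian digraph of small degree [CEP18];
- well-linked clusters and extremal partitions [CKS05, Chu16];
- the entropy analysis of the cut-matching game [KKOV07];
- isolating cuts by binary codes [LP20];
- random intermediate destinations [VB81];
- the sawtooth cycles used for confluent flows [CKL+07].

### 1.2 Organization and Preliminaries

**Organization.** Section 2 is an overview. Section 3 reduces Theorem 1.2 to finding a two-layer network, and Section 4 finds one. Section 5 proves Lemma 1.4.

**Preliminaries.** Logarithms are binary. Digraphs have no loops but may have parallel arcs. We write $\delta(S)$ for the set of arcs with exactly one end in $S$, and call $|\delta(S)|$ the *boundary* of $S$. We write $\mathrm{out}(S)$ for the number of arcs leaving $S$. A digraph is *Eulerian* if every vertex has equal in- and out-degree. In that case $|\delta(S)|=2\,\mathrm{out}(S)$.

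A set $Y$ is *$\alpha$-linked* if $\mathrm{out}(S)\ge\alpha\min\{|Y\cap S|,|Y\setminus S|\}$ for all $S$.

**Fact 1.5** ([LR99, KPRT97]). *If $Y$ is $\alpha$-linked, then each ordered pair $y,y'\in Y$ has a rational probability distribution on directed $y$–$y'$ paths with the following property. For independent uniform $y,y'$, each arc is used with probability $O(\log^2|Y|/(\alpha|Y|))$.*

A set $C$ is *$L$-solid* if every zero-sum function $d:\delta(C)\to[-1,1]$ can be routed inside $C$ with at most $L$ units on each arc. Here arcs are used in either direction, and $d(e)$ units enter at the end of $e$ in $C$. The next two lemmas are standard, and Appendix A.2 proves them.

**Lemma 1.6.** *If $|\delta(C)|\le B$ and $L\ge16\log B$, then $C$ can be partitioned into $L$-solid sets of boundary at most $|\delta(C)|$, with at most $8|\delta(C)|\log B/L$ arcs between them.*

**Lemma 1.7** (The game). *Start with the empty graph $W$ on $h$ vertices, and fix $1\le s<h$ and $\varepsilon>0$. While $W$ has a partition into parts of size at most $s$ with at most $\varepsilon h/100$ edges between parts, choose one. An opponent then adds a matching of at least $\varepsilon h$ edges, each joining different parts.*

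*The game ends within $O(\varepsilon^{-1}\log h)$ rounds. At the end, some set of more than $s$ vertices induces a subgraph of edge expansion at least $\varepsilon/(100\log h)$.*

In Sections 3 and 4 we fix $D,\tau,\ell$ as in Theorem 1.2. We may assume that $\tau\ge\ell^a$ with $a$ large, and hence that $\ell$ is large. We write $\mathrm{poly}$ for a quantity bounded by $\ell^{O(1)}$, with an exponent that does not depend on $a$.

## 2 Technical Overview

**Two Layers Simulate One Undirected Flow.** We work in an Eulerian digraph $G$ of small degree, built from paths of $D$, and we divide it into regions. In each region, $G$ carries flow from the entering arcs to the leaving arcs. This flow can be perturbed by an undirected flow $d$ and remain nonnegative.

We disentangle two such flows separately. Their difference routes $d$, although Lemma 1.4 gives no control over the pairings. So each region can play one round of the game at congestion 2. It remains to find many *strands* that all visit the same long list of regions.

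**Finding Strands.** Outside the feedback vertex set, $G$ is acyclic. If some part of it is expensive to cut into small clusters, we slice that part along a topological order. The slices lie in series, so strands come for free.

Otherwise $G$ splits into solid boxes with few arcs between them. The danger is now that every disentangled path returns to the box it came from. We prevent this by adding a circulation with large net flow between pairs of boxes, which forces many paths to touch three boxes. Two of the three boxes extend the strands, and the third plays the game.

## 3 Reducing Half-Integral Routing to Finding Two-Layer Networks

A *circulation in $D$* is an Eulerian digraph $G$ obtained from $D$ by deleting, duplicating and subdividing arcs. Partition $V(G)$ into *regions*. An arc between different regions is a *port*. It is an *exit* of one region and an *entry* of the other.

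A *demand* in a region $R$ is an integer function $d$ on $\delta(R)$ with sum zero. It is *$L$-routable* if $|d|\le L$ and it can be routed in the undirected graph $G[R]$ with at most $L$ units on each edge.

**Definition 3.1** (Wiring). An *$(L,d)$-wiring* of $R$ is a multiset of *wires*. Each wire is a pair (entry, exit) of $R$. Every entry $e$ lies in $L+d(e)$ wires, and every exit $e$ lies in $L-d(e)$ wires. A *real* wire comes with a directed path in $G[R]$ from the head of its entry to the tail of its exit. The other wires are *fake*.

We view wires as arcs between ports. For every set $S$ of ports, an $(L,d)$-wiring satisfies

$$\#\{\text{wires leaving }S\}-\#\{\text{wires entering }S\}=L\cdot x_R(S)+d(S),\tag{1}$$

where $x_R(S)$ is the number of entries of $R$ in $S$ minus the number of exits of $R$ in $S$.

**Proposition 3.2.** *Let $G$ have in-degrees at most $c$, let $d$ be $L$-routable in $R$, and let $0<\zeta<1$. Then $R$ has an $(L,d)$-wiring in which at most a $\zeta$-fraction of the wires are fake and each real wire meets at most $(2Lc/\zeta)^{O(1)}$ others.*

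*Proof.* Put $L$ units on every arc of $G[R]$ and add an integral undirected flow routing $d$. The result is a nonnegative integral flow with supply $L+d(e)$ at each entry and demand $L-d(e)$ at each exit. At most $2Lc$ units pass through any vertex. Decompose the flow into paths, discard cycles, and apply Lemma 1.4. Pair the unused supplies and demands by fake wires. ∎

All wirings below come from Proposition 3.2 with one common *error* $\zeta$.

**Definition 3.3** (Two-layer network). A *two-layer network* gives each region at most two wirings, one in each layer. Let $H$ be the digraph whose vertices are the ports and whose arcs are the wires. The network has *quality* $M$ if:

- the in-degrees of $G$ and all values of $L$ are at most $M$;
- $H$ has at most $M\tau$ vertices and at most $M\tau$ arcs;
- $H$ has a $(1/M)$-linked set $Y$ with $|Y|\ge\tau/M$.

**Lemma 3.4.** *There is $M=\mathrm{poly}$ such that, for every $\zeta$, the digraph $D$ has a two-layer network of quality $M$ and error $\zeta$.*

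The proof is in Section 4. It is important that $M$ does not depend on $\zeta$.

*Proof of Theorem 1.2.* By Fact 1.5, a random path of $H$ between independent uniform vertices of $Y$ uses each wire with probability at most $M'/\tau$. Here $M'=\mathrm{poly}$ does not depend on $\zeta$. Put $J=10^4MM'$ and $\zeta=1/J$.

A path is *bad* if it is trivial, uses a fake wire, or has more than $J$ wires. Each of these events has probability at most $10^{-4}$.

The two *halves* of $y\in Y$ are the random path from $y$ to a uniform vertex of $Y$, and the random path from a uniform vertex of $Y$ to $y$. Call $y$ *sound* if each of its halves is bad with probability at most $1/100$. By Markov's inequality, at least half of $Y$ is sound.

Two real wires *conflict* if they are in the same layer and their paths meet. In particular, a real wire conflicts with itself. Each conflicts with at most $\mathrm{poly}$ wires. Two walks conflict if they contain conflicting wires.

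*Choosing $I$.* Let $\chi(y,y')$ be the probability that independent halves of $y$ and $y'$ are both not bad and conflict, summed over the four choices of halves.

A half that is not bad conflicts with at most $\mathrm{poly}$ wires. The expected number of halves, over all $y'\in Y$, that use a given wire is at most $2|Y|M'/\tau\le2MM'$. Hence $\sum_{y'}\chi(y,y')\le T$ for some $T=\mathrm{poly}$.

Sample each sound vertex with probability $1/(2000T)$. Delete each sampled $y$ whose $\chi$-sum to the other sampled vertices exceeds $1/1000$. In expectation at least half of the sample survives. So there is a set $I$ of $\tau/\mathrm{poly}$ sound ports with

$$\sum_{y'\in I\setminus\{y\}}\chi(y,y')\le 1/1000\qquad\text{for all }y\in I.$$

*Choosing the walks.* Take disjoint classes $\{s,t\}\subseteq I$, where $s=t$ is allowed. A *candidate* for a class is the random closed walk $s\to m\to t\to m'\to s$, where $m,m'$ are uniform in $Y$. It consists of four halves. With probability at least $0.96$ none of them is bad, and then we call the candidate *good*.

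The *weight* of a good candidate is the sum, over the other classes, of the probability that their candidate is good and conflicts with it. Counting other candidates as weight zero, the expected weight is at most $4\cdot2/1000<1/100$. Discard good candidates of weight above $1/4$. Each class retains probability at least $0.92$.

Replace each retained candidate by a number of copies proportional to its probability. Join conflicting candidates of different classes. Since $0.92\ge2\cdot\frac14$, Theorem 1.3 selects one candidate per class with no conflicts.

The selected candidates expand to closed walks in $D$. Every vertex of such a walk lies on one of its wires. So each vertex of $D$ lies on at most one walk per layer, and on at most two in total.

Finally, replace each port in $I$ by the head of the arc of $D$ from which it arose. Applying the conclusion to singletons shows that at most two ports give the same vertex. Keep one of them. ∎

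## 4 Finding Two-Layer Networks

### 4.1 An Eulerian Digraph and a Dichotomy

The following move will be used twice. Suppose that $h$ elements are partitioned into parts of size at most $h/4$. Then we can group the parts into two sides of size at least $h/4$. We pick sets $A,A'$ of size $\lceil h/4\rceil$ on opposite sides. Any perfect matching between $A$ and $A'$ is a legal reply in the game with $s=h/4$ and $\varepsilon=1/4$.

Play this game on $\lceil\tau/\ell\rceil$ vertices of the well-linked set. In each round take disjoint paths from $A$ to $A'$, and also disjoint paths from $A'$ to $A$. The first family gives the matching.

Let $G$ be the union of all these paths, with multiplicities. It is Eulerian, and its in-degrees are at most $c=O(\ell)$. The edges of $W$ correspond to arc-disjoint paths in $G$. So $G$ has an $\Omega(1/\ell)$-linked set $X$ with $\tau/(4\ell)\le|X|\le\tau$. We call its members *terminals*.

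Let $Z$ be the union of $X$ and the given feedback vertex set. Then $G-Z$ is acyclic, and at most $4c\tau$ arcs have an end in $Z$. Put

$$B=\tau/\ell^{500},\qquad\psi(x)=\ell^{35}\,x\,(x/B)^{1/10}.$$

For $U\subseteq V(G)\setminus Z$, consider all partitions of $U$ into sets of boundary at most $B$. Let $m(U)$ be the least number of arcs between the parts of such a partition. Call $U$ *deep* if

$$|\delta(U)|\le4c\tau\quad\text{and}\quad m(U)>\psi(|\delta(U)|).$$

We prove Lemma 3.4 separately according to whether a deep set exists.

### 4.2 Networks from a Deep Set

Let $U$ be an inclusion-minimal deep set, and write $|\delta(U)|=2q$. Then $2q>B$, since otherwise $m(U)=0$. Put

$$\gamma=\ell^{34},\qquad\varepsilon=\ell^{-32},\qquad\theta=\psi(2q)/(4\gamma)\ge2q.$$

The arcs with an end in $U$ split into $q$ directed paths. Each enters $U$, follows a fixed topological order of $G-Z$, and leaves $U$.

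Cut $U$ along this order, greedily, into shortest intervals $J$ with $m(J)\ge\theta$. Each has $m(J)\le\theta+2c$. We obtain at least $\gamma$ such intervals. Otherwise $U$ is covered by at most $\gamma$ intervals with at most $\gamma q$ arcs between them, and

$$m(U)\le\gamma(\theta+2c+q)<\psi(2q).$$

Let $J_1,\dots,J_\gamma$ be the first $\gamma$ intervals.

**Lemma 4.1.** *Let $J$ be one of these intervals, and partition its entries into classes of size at most $B/4$. Then there are a union $A$ of classes and a 1-routable demand $d$ in $J$ with the following values: $1$ on at least $\varepsilon q$ entries in $A$, $-1$ on equally many entries outside $A$, and $0$ elsewhere.*

*Proof.* For $S\subseteq J$ and a set $A$ of entries, let $\mathrm{cost}(S,A)$ count:

- the arcs between $S$ and $J\setminus S$;
- the entries in $A$ whose head is outside $S$;
- the entries outside $A$ whose head is in $S$.

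Suppose that the lemma fails. By max-flow min-cut, every union $A$ of classes has a set $S$ of cost below $\varepsilon q$.

Give the classes distinct binary codes of length $2\ell$, and choose such a set $S$ for each bit. These sets assign a code to every vertex of $J$. Let $S_i$ be the set of vertices with the code of class $A_i$. Each arc or entry counted by some $\mathrm{cost}(S_i,A_i)$ is counted for some bit, and is counted for at most two indices $i$. Therefore

$$\sum_i\mathrm{cost}(S_i,A_i)\le x:=4\ell\varepsilon q.$$

Keep $S_i$ if its cost is at most $B/4$. A kept set has at most $B/2$ entering arcs, so its boundary is at most $B$.

Let $J_0$ be the rest of $J$. An arc entering $J_0$ is either counted in the cost of a kept set or belongs to a class whose set was not kept. Such a class is smaller than its cost. Hence $|\delta(J_0)|\le2x$.

By minimality, $J_0$ is not deep. So

$$m(J)\le\psi(2x)+x=(4\ell\varepsilon)^{11/10}\,\psi(2q)+x<\theta,$$

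a contradiction. ∎

Subdivide arcs and add the new vertices to the intervals, so that each of the $q$ paths visits $J_1,\dots,J_\gamma$ in order. Every interval now has $q$ entries, and the exits of $J_t$ are the entries of $J_{t+1}$. Lemma 4.1 remains true, with $d=0$ on entries whose head is new. The regions are the intervals and the remainder of $G$.

We play the game with $h=q$, $s=B/4$ and the above $\varepsilon$. Its vertices are $q$ *strands*, which start at the entries of $J_1$. In round $t$ the strands end at the entries of $J_t$, so the chosen partition is a partition of these entries. Take $d$ from Lemma 4.1, and give $J_t$ a $(1,d)$-wiring and a $(1,-d)$-wiring.

Subtracting the two instances of (1) shows that at least $2d(S)$ wires of $J_t$ cross any set $S$ of ports. Hence $d$ can be routed along these wires by edge-disjoint undirected paths. These paths give a legal matching for round $t$.

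The wires of $J_t$ also form a 2-regular bipartite graph between entries and exits. We extend the strands along a perfect matching of this graph.

The game ends within $O(\ell^{33})\le\gamma$ rounds. Give every remaining region two $(1,0)$-wirings. Then $H$ is Eulerian and has $O(\gamma q)$ arcs.

Each edge of $W$ gives an undirected walk in $H$ between the first ports of its two strands. Together these walks use each wire at most $\gamma+1$ times. So the expanding set of Lemma 1.7 gives a $(1/\mathrm{poly})$-linked set of more than $B/4$ ports. This proves Lemma 3.4 in this case.

### 4.3 Networks without a Deep Set

Now $V(G)\setminus Z$ is not deep. Partition it optimally and add the vertices of $Z$ as singletons. With $\kappa=\ell^{87}$, this partition has at most

$$\psi(4c\tau)+4c\tau\le\kappa\tau/2$$

arcs between its parts.

**Lemma 4.2.** *$V(G)$ can be partitioned into $Q\le\mathrm{poly}$ regions called boxes and one further region $R_0$, such that:*

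- *every box is $\mathrm{poly}$-solid;*
- *every region has boundary at most $6B$ and contains $O(\ell B)$ terminals;*
- *at most $\kappa\tau$ arcs join different regions.*

*Proof.* Put $n_0=\lceil8\kappa\tau/B\rceil+1$ and $L_0=100\ell n_0^2$. A *cluster* is an $L_0$-solid set of boundary at most $B$ that contains at most half of the terminals. As $X$ is $\Omega(1/\ell)$-linked, a cluster $C$ contains $O(\ell|\delta(C)|)$ terminals.

Choose a partition into clusters with the fewest arcs between clusters. By Lemma 1.6 there are at most $\kappa\tau$ such arcs. Call a cluster *small* if its boundary is below $B/2$, and *big* otherwise. There are $Q\le4\kappa\tau/B$ big clusters.

At most $B$ arcs join two small clusters. To see this, pack the small clusters into at most $n_0$ groups, each with boundaries summing to at most $B/2$. If the claim fails, some two groups together contain at least $B/n_0^2$ such arcs. Their union has boundary at most $B$ and $O(\ell B)\le|X|/2$ terminals. Lemma 1.6 repartitions it with fewer arcs, a contradiction.

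Let $R_0$ be the union of the small clusters that have at most half of their boundary arcs to big clusters. Their boundaries sum to at most $4B$.

For any other small cluster $C$, call a big cluster *eligible* if at least $|\delta(C)|/(4Q)$ arcs join the two. The eligible clusters account for at least a quarter of $\delta(C)$. Assign the weight $|\delta(C)|$ fractionally to them, in proportion to the numbers of arcs. Each big cluster receives weight at most $4B$.

A fractional assignment can be rounded within its support so that each load rises by at most the largest weight [LST90]. Define a box as a big cluster together with the small clusters assigned to it. The boundaries of these clusters sum to at most $6B$.

To route a demand in a box, spread the net demand of each small cluster evenly over its arcs to the big cluster. Each such arc carries at most $4Q$ units. Then route inside each cluster. Thus boxes are $4QL_0$-solid. ∎

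Put $h=\lfloor B/(Q+1)^3\rfloor\ge\tau/\mathrm{poly}$. A wire *touches* a box if one of its two ports is an entry or exit of that box.

**Lemma 4.3.** *We can replace each arc of $G$ by between $1$ and $\mathrm{poly}$ copies to get an Eulerian digraph $G^*$, and give each region a $(1,0)$-wiring, so that the following holds. There are distinct boxes $C_1,\dots,C_n$ and sets $F_1,\dots,F_n$ of $h$ wires each, such that:*

1. *every wire in $F_i$ touches $C_i$ and $C_{i+1}$, with indices modulo $n$;*
2. *for at least $\ell^2$ indices $i$, there is a pendant box touched by every wire in $F_i$.*

*The pendant boxes are distinct and differ from $C_1,\dots,C_n$.*

*Proof.* Let $\Gamma$ be the undirected graph of adjacent regions. Let $e(xy)$ be the number of arcs of $G$ between regions $x$ and $y$.

Take the random paths of Fact 1.5 between uniform terminals. Such a path uses each arc with probability at most $\ell^5/\tau$. It therefore has the following properties:

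- It visits any given region with probability at most $\pi=7\ell^5B/\tau$.
- The expected number of ports it uses, plus one, is at most $r=2\kappa\ell^5$.
- With probability $1-O(\pi)$, it avoids $R_0$ and all edges $xy$ with $e(xy)<h$.

In particular, two independent random paths share a region with probability at most $r\pi$.

*Step 1: key edges.* Let $P^-,P,P^+$ be consecutive random paths through four independent uniform terminals. Suppose that $P^-$ and $P^+$ share no region.

The net flow of $P$ in $\Gamma$ is a unit flow from a region of $P^-$ to a region of $P^+$. By a fixed rule, choose a minimal path in its support that joins the regions of $P^-$ to those of $P^+$. Call this path the *bridge*, and call its first edge the *key edge*. Neither $P^-$ nor $P^+$ traverses an edge of the bridge.

Let $\mu(xy)$ be the probability that the key edge is $xy$. Then $\mu(xy)\le\ell^5e(xy)/\tau$. Call $xy$ *good* if

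$$\mu(xy)\ge e(xy)/(10\kappa\tau).$$

The edges that are not good have total probability at most $1/10$.

*Step 2: forcing net flow.* Add a fourth random path to close $P^-,P,P^+$ into a closed walk $\Omega$. This path is independent of $P$. Let $\mathcal E$ be the event that $\Omega$ uses ports at most $40r$ times and has nonzero net flow on some good edge. Considering the key edge gives

$$\Pr[\mathcal E]\ge1-0.1-0.1-2r\pi\ge1/2.$$

Orient the good edges independently at random. For a flow $f$ in $G$, let $\sigma(f)$ be the sum of its net flows along these oriented edges. Define the signed circulation

$$f=\tau\,\mathbb E_\Omega\big[\mathbf 1_{\mathcal E}\,\sigma(\Omega)\,\Omega\big].$$

On every arc, $|f|\le\Lambda:=160r\ell^5$. Averaging over the orientations,

$$\mathbb E\,\sigma(f)=\tau\,\mathbb E\big[\mathbf 1_{\mathcal E}\,\sigma(\Omega)^2\big]\ge\tau/2.$$

Fix an orientation with $\sigma(f)\ge\tau/2$. The polytope of circulations with $|f|\le\Lambda$ is integral, so we may take $f$ to be integral.

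Let $G^*$ have $\Lambda+1\pm f(e)$ copies of each arc $e$, using one common sign. This number lies between $1$ and $3\Lambda$. For one of the two signs, the absolute net flows of $G^*$ on good edges sum to at least $\tau/2$. Use that sign, and fix a $(1,0)$-wiring of each region of $G^*$.

Name the ends of a good edge $xy$ so that the net flow from $x$ to $y$ is nonnegative. For $z\notin\{x,y\}$, let $t(xy,z)$ count the wires of $y$ that enter from $x$ and exit to $z$. These wires touch $x$, $y$ and $z$.

The sum $\sum_z t(xy,z)$ is at least the net flow on $xy$ and at most $3\Lambda e(xy)$. Also $\sum_{xy}t(xy,z)\le18\Lambda B$ for each $z$. Reset $t(xy,z)$ to zero if $z=R_0$ or $t(xy,z)<h$. This loses $O(\Lambda B)$ in total, so the remaining values sum to at least $\tau/4$.

Given a good key edge $xy$, choose a *partner* $z$ with probability $t(xy,z)/(3\Lambda e(xy))$. Otherwise choose no partner. The two bounds on $\mu$ give, for every region $z$,

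$$\Pr[\text{a partner is chosen}]\ge\frac1{120\Lambda\kappa},\qquad\Pr[\text{the partner is }z]\le\pi.$$

*Step 3: a random cycle.* Take $N=1440\,\ell^2\Lambda\kappa$ independent uniform terminals in cyclic order. Join consecutive terminals by random paths $P_1,\dots,P_N$.

For each $i$ divisible by 3, take the bridge of $(P_{i-1},P_i,P_{i+1})$. For each $i$ divisible by 6, also draw a partner $z_i$. These draws are independent of each other. Moreover, $z_i$ is independent of $P_j$ whenever $i$ and $j$ have cyclic distance at least 3.

The expected number of partners is at least $2\ell^2$, and

$$N^2r\pi=O(\kappa^5\ell^{34}B/\tau)=O(\ell^{-31}).$$

So with positive probability all of the following hold:

- Nonconsecutive paths share no region.
- No path visits $R_0$ or uses an edge with $e(xy)<h$.
- At least $\ell^2$ partners are chosen, and they are distinct.
- Each $z_i$ avoids every $P_j$ at cyclic distance at least 3.

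Join the bridges at $i$ and $i+3$ by a path of $\Gamma$ within $P_{i+1}\cup P_{i+2}$. This gives a cycle $\Pi$ of boxes.

Consider a partner $z_i$, and let $u,v$ be the ends of its key edge in their order on $\Pi$. At least $h$ wires touch all of $u,v,z_i$. If $z_i$ lies on $\Pi$, it lies in the *window* formed by bridge $i$ and the two adjacent joining paths. The windows of different partners are disjoint. There are three cases.

- If $z_i$ is not on $\Pi$, use these wires for the edge $uv$, with pendant $z_i$.
- If $z_i$ comes after $v$, delete the boxes strictly between $u$ and $z_i$. Use the wires to link $u$ and $z_i$, with pendant $v$.
- If $z_i$ comes before $u$, delete the boxes strictly between $z_i$ and $v$. Use the wires to link $z_i$ and $v$, with pendant $u$.

For every other edge of the cycle, take $h$ wires that start at ports between its two boxes. ∎

**Completing the Network.** The wirings of Lemma 4.3 form the first layer. They define a permutation of the ports.

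Suppose that a box is touched by two equally large sets of first-layer wires. Put $+1$ on a touching port of each wire of the first set, and $-1$ on one of each wire of the second set. By solidity, this demand $d$ is $L$-routable for some $L=\mathrm{poly}$. Give the box an $(L,d)$-wiring in the second layer.

For every set $S$ of ports, at most $\mathrm{out}_H(S)$ first-layer wires enter $S$. Applying (1) to both layers therefore gives

$$d(S)\le(L+1)\,\mathrm{out}_H(S).$$

This already holds for the first layer together with the new wiring. By max-flow min-cut, the first set of wires is perfectly matched to the second by directed paths in $H$ that use each arc at most $L+1$ times.

Use each box $C_i$ in this way to match $F_{i-1}$ to $F_i$. Following the matchings from $F_1$ to $F_n$ defines $h$ *strands*, each with one wire in every $F_i$.

Play the game on the strands with $s=h/4$ and $\varepsilon=1/4$. In each round, use one fresh pendant box to match $A$ to $A'$, and another to match $A'$ to $A$. The first matching is added to $W$. There are $O(\ell)$ rounds, so the pendant boxes suffice. The resulting $H$ has at most $\tau\cdot\mathrm{poly}$ vertices and arcs.

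It remains to find a linked set. Fix a set $S$ of ports and put $o=\mathrm{out}_H(S)$. Call a first-layer wire *inside* if its first port is in $S$, and *outside* otherwise. At most $2o$ first-layer wires have exactly one port in $S$. So each matching has at most $(L+5)o$ pairs going from an inside wire to an outside wire.

The $n\le Q$ matchings along the cycle form a permutation of the disjoint union of the sets $F_i$. They therefore have equally many pairs crossing in each direction. Hence all but $\mathrm{poly}\cdot o$ strands are entirely inside or entirely outside.

Put each strand on the side of its wire in $F_1$. The game matchings then have at most $\mathrm{poly}\cdot o$ pairs going from an inside strand to an outside strand. The two matchings of a round form a permutation of $A\cup A'$, so the same bound holds in the opposite direction. Thus at most $\mathrm{poly}\cdot o$ edges of $W$ cross.

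Let $Y$ consist of the first ports of the $F_1$-wires of the strands in the expanding set from Lemma 1.7. Then $|Y|>h/4$, and $Y$ is $(1/\mathrm{poly})$-linked in $H$. None of our bounds depends on $\zeta$, so Lemma 3.4 follows. ∎

## 5 Disentangling Paths: Proof of Lemma 1.4

Attach a new source vertex and a new sink vertex to each path. The paths form an integral flow, with at most $c$ units through each vertex. Cancel directed cycles, so that its support is acyclic. Put

$$\beta=(\zeta/20c)^2,\qquad\eta=\zeta\beta/(40c).$$

### 5.1 The Process

We process vertices backward from the sinks. The processed vertices are partitioned into *cells*. Each cell is a tree directed toward its root, and the root is either a sink or a *fork*. A fork has a probability distribution on arcs into older cells. Initially each sink is a cell.

The *walk* from a cell follows the tree to the root, and ends there if the root is a sink. At a fork it stops with probability $\eta$. Otherwise it follows a random arc of the fork and continues in the new cell.

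For a cell $a$, let $w_a$ be the vector of probabilities that its walk ends at each sink. Let $u_a$ be the vector of probabilities that it visits each cell. Then $\|w_a\|_1\le1$ and $\|u_a\|_1\le1/\eta$.

We maintain an integral flow from the unprocessed sources to the cells, through unprocessed vertices, with at most $c$ units through each of these vertices. Unprocessed vertices without flow are deleted. The flow from one vertex into one cell is kept on a single arc.

A cell is *active* if it receives flow. Its *mass* $m_a$ is the flow it receives plus the number of sources it contains.

Form an auxiliary digraph from the support of the flow. Contract the active cells, and add the reverse of every arc that enters a cell. Apply the first possible operation below.

1. **Absorb.** If all flow leaving a vertex $v$ enters one cell, add $v$ to that cell.

2. **Cancel.** Suppose that the auxiliary digraph has a directed cycle of length at least 3. Decrease the flow on its forward arcs, and increase it equally on the arcs it traverses in reverse, until some arc has flow zero. This preserves conservation and all masses. It does not increase the flow through any unprocessed vertex.

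3. **Fork or round.** Otherwise, consider a strong component with no outgoing arcs. It has more than one node and all its cycles have length 2. So it is a bidirected tree whose edges join vertices to cells.

   Each of its vertices sends flow only to cells, and to at least two of them. Hence some leaf is a cell $a$ that receives flow from just one vertex $v$. Let $b$ be another cell that receives flow from $v$. Write $f_a,f_b$ for the two amounts.

   - If $\|w_a-w_b\|_2^2>\beta$, make $v$ a new cell. Its root $v$ is a fork, with probabilities proportional to the flow leaving $v$.
   - Otherwise, with probability $f_b/(f_a+f_b)$ redirect the flow $f_a$ to $b$. With the remaining probability redirect $f_b$ to $a$.

Every operation processes a vertex or removes an arc, so the process ends. At the end, every source lies in a cell.

### 5.2 Analysis

Creating a fork activates one cell and deactivates $a$. No operation increases the number of active cells. Hence at most $p$ rounding steps deactivate their cell $a$.

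Let $\xi$ be the signed mass moved from $a$ to $b$ in a rounding step. Conditionally on the past, it has mean zero and

$$\mathbb E\,\xi^2=f_af_b\le c^2\Pr[a\text{ is deactivated}].$$

Summing over all rounding steps gives

$$\mathbb E\sum\xi^2\le c^2p.\tag{2}$$

**The number of forks.** The potential $\sum_am_a\|w_a\|_2^2$ starts at $p$ and is nonnegative. Rounding preserves its expectation.

Suppose that a fork is created with outgoing flows $f_i$ to cells $a_i$. Let $\bar w$ be the weighted mean of the vectors $w_{a_i}$. The new cell has vector $(1-\eta)\bar w$, so the potential drops by at least

$$\sum_if_i\|w_{a_i}-\bar w\|_2^2\ge\tfrac12\|w_a-w_b\|_2^2>\beta/2.$$

Here we used that the flows are positive integers. The expected number of forks is therefore at most $2p/\beta$.

**The loads of the sinks.** The vector $y=\sum_am_aw_a$ starts as the all-ones vector. Rounding adds the martingale increment $\xi(w_b-w_a)$, where $\|w_b-w_a\|_2^2\le\beta$. Creating a fork changes $y$ by at most $\eta c$ in the $\ell_1$ norm. By (2) and Cauchy–Schwarz, the final vector satisfies

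$$\mathbb E\|y-\mathbf 1\|_1\le pc\sqrt\beta+2\eta cp/\beta=\zeta p/10.$$

**The loads of the cells.** Let $\lambda=\sum_am_au_a$. Rounding adds the martingale increment $\xi(u_b-u_a)$, where $\|u_b-u_a\|_2^2\le2/\eta$. Creating a fork adds a coordinate of size at most $c$ and increases no other coordinate. Thus

$$\mathbb E\|\lambda\|_2^2\le p+2c^2p/\beta+2c^2p/\eta.$$

By Markov's inequality, some outcome satisfies both

$$\|y-\mathbf 1\|_1\le\zeta p/2\qquad\text{and}\qquad\sum_a\lceil\lambda_a\rceil^2\le Kp,$$

where $K=(2c/\zeta)^{O(1)}$.

**Extracting the paths.** In this outcome, start one walk at each source. Discard the stopped walks and any excess above one unit at a sink. What remains is a fractional flow of value at least $(1-\zeta/2)p$ in the acyclic network of cells. It sends at most $\lambda_a$ through cell $a$.

By flow integrality, there are at least $(1-\zeta/2)p$ paths with distinct sources and distinct sinks, at most $\lceil\lambda_a\rceil$ of which visit cell $a$. Two paths can meet only in a common cell. So at most $Kp$ ordered pairs of paths meet.

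Discard every path that meets more than $2K/\zeta$ others. This removes at most $\zeta p/2$ paths and proves the lemma. ∎

## References

- [AKKW16] S. A. Amiri, K. Kawarabayashi, S. Kreutzer, P. Wollan. The Erdős–Pósa property for directed graphs. arXiv, 2016.
- [BHHS25] M. Bucić, Z. He, S.-E. Huang, T. Saranurak. Disjoint paths in expanders in deterministic almost-linear time via hypergraph perfect matching. arXiv, 2025.
- [CEP18] C. Chekuri, A. Ene, M. Pilipczuk. Constant congestion routing of symmetric demands in planar directed graphs. *SIAM J. Discrete Math.*, 2018.
- [Chu16] J. Chuzhoy. Routing in undirected graphs with constant congestion. *SIAM J. Comput.*, 2016.
- [CILNS26] V. Campos, A. Ibiapina, R. Lopes, R. Nogueira, I. Sau. Toward a human-friendly proof of a polynomial bound for the Directed Grid Theorem. arXiv:2611.34710.
- [CKL+07] J. Chen, R. Kleinberg, L. Lovász, R. Rajaraman, R. Sundaram, A. Vetta. (Almost) tight bounds and existence theorems for single-commodity confluent flows. *J. ACM*, 2007.
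- [CKS05] C. Chekuri, S. Khanna, F. B. Shepherd. Multicommodity flow, well-linked terminals, and routing problems. STOC 2005.
- [CLNS26] V. Campos, R. Lopes, R. Nogueira, I. Sau. Polynomial directed treewidth forces a large bramble with congestion two. arXiv:2610.13270.
- [CSS19] T. Carpenter, A. Salmasi, A. Sidiropoulos. Routing symmetric demands in directed minor-free graphs with constant congestion. APPROX 2019.
- [EP65] P. Erdős, L. Pósa. On independent circuits contained in a graph. *Canad. J. Math.*, 1965.
- [GSS26] E. Galby, R. Sharma, B. van der Steenhoven. A polynomial Erdős–Pósa bound for Eulerian digraphs. arXiv:2611.06250.
- [Hax95] P. Haxell. A condition for matchability in hypergraphs. *Graphs Combin.*, 1995.
- [Hax01] P. Haxell. A note on vertex list colouring. *Combin. Probab. Comput.*, 2001.
- [JRST01] T. Johnson, N. Robertson, P. Seymour, R. Thomas. Directed tree-width. *J. Combin. Theory Ser. B*, 2001.
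- [KKOV07] R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, UC Berkeley, 2007.
- [KPRT97] P. Klein, S. Plotkin, S. Rao, É. Tardos. Approximation algorithms for Steiner and directed multicuts. *J. Algorithms*, 1997.
- [LP20] J. Li, D. Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. FOCS 2020.
- [LR99] T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. *J. ACM*, 1999.
- [LST90] J. K. Lenstra, D. Shmoys, É. Tardos. Approximation algorithms for scheduling unrelated parallel machines. *Math. Program.*, 1990.
- [MMPRS22] T. Masařík, I. Muzi, M. Pilipczuk, P. Rzążewski, M. Sorge. Packing directed cycles quarter- and half-integrally. *Combinatorica*, 2022; arXiv:1907.02494.
- [Ree99] B. Reed. Introducing directed tree width. *Electron. Notes Discrete Math.*, 1999.
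- [RRST96] B. Reed, N. Robertson, P. Seymour, R. Thomas. Packing directed circuits. *Combinatorica*, 1996.
- [RW12] B. Reed, D. Wood. Polynomial treewidth forces a large grid-like-minor. *European J. Combin.*, 2012.
- [Sey95] P. Seymour. Packing directed circuits fractionally. *Combinatorica*, 1995.
- [VB81] L. Valiant, G. Brebner. Universal schemes for parallel communication. STOC 1981.

## A Omitted Proofs

### A.1 Proof of Theorem 1.1

We use two facts about a digraph $D$ of directed treewidth $w$.

- For every $Z\subseteq V(D)$, some set $S$ of at most $w+1$ vertices leaves at most $|Z|/2$ vertices of $Z$ in each strong component of $D-S$ [JRST01].
- $D$ has a well-linked set of size $\Omega(w)$ [Ree99].

Let $Z$ be a minimum feedback vertex set, with $|Z|=\tau\ge1$, and put $x=\log(2\tau)$. We show by induction on $\tau$ that $D$ has a half-integral family of at least $\tau/(Ax^a)$ cycles, with repetitions allowed. Here $A$ is a large constant. When this quantity is at most 1, a single cycle suffices.

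If $w+1>\tau/x$, apply Theorem 1.2 with $\ell=O(x)$ and singleton classes. Each closed walk contains a cycle, so the claim follows.

Otherwise take $S$ as above, with $|S|\le\tau/x$. Let $\tau_i$ be the feedback vertex numbers of the strong components of $D-S$. Then $\tau_i\le\tau/2$ and $\sum_i\tau_i\ge\tau(1-1/x)$. By induction, the components together give at least

$$\frac{\tau(1-1/x)}{A(x-1)^a}\ge\frac{\tau}{Ax^a}$$

cycles.

No cycle occurs more than twice in a half-integral family. So if there are no $k$ distinct cycles of congestion 2, then $\tau/(Ax^a)<2k$. This gives $\tau=O(k\log^ak)$. ∎

### A.2 Proofs of Lemmas 1.6 and 1.7

*Proof of Lemma 1.6.* Put $x=|\delta(C)|$. We prove the bound $g(x)=8x\log x/L$ by induction on $|C|$.

If $C$ is not $L$-solid, max-flow min-cut splits it into two sets that meet $x_1\le x_2$ arcs of $\delta(C)$ and are joined by $y<x_1/L$ arcs. Their boundaries satisfy $x_1+y\le x/\sqrt2$ and $x_2+y\le x$. Hence

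$$y+g(x_1+y)+g(x_2+y)\le g(x)+y+\frac8L\left(2y\log x-\frac{x_1}2\right)\le g(x).\qquad∎$$

*Proof of Lemma 1.7.* Each vertex holds a probability distribution, initially concentrated on itself. Whenever a matching is added, matched vertices average their distributions.

Fix the partition chosen in some round. The total mass that vertices hold outside their own parts is at most the number of edges between parts. So at most $\varepsilon h/10$ vertices hold more than $1/10$ of their mass outside their own part.

At least $0.9\,\varepsilon h$ new edges therefore join distributions at total variation distance at least $0.8$. By Pinsker's inequality, each such edge raises the total entropy by $\Omega(1)$. No edge lowers it, and it never exceeds $h\log h$. This bounds the number of rounds.

At the end, repeatedly split $W$ along cuts of expansion below $\alpha=\varepsilon/(100\log h)$. Charging each cut to its smaller side shows that at most $\alpha h\log h=\varepsilon h/100$ edges are removed. Since the game has ended, some resulting piece has more than $s$ vertices. ∎
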